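\documentclass{amsart}
\usepackage{amsmath,amssymb,booktabs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Qbar}{\overline{\QQ}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tors}{\mathrm{tors}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Mazur's theorem for split abelian surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

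\begin{abstract}
Let $A$ be an abelian surface over $\QQ$ that is geometrically isogenous to a
product of elliptic curves. We show that $A$ has at most $256$ rational torsion
points, and that the only primes that can divide their number are $2$, $3$, $5$,
$7$, $11$, $13$, and $19$. Both statements are sharp, and $19$ occurs only in
the isogeny class of $J_1(13)$. We also find all the squarefree integers that
occur as orders of rational points. The largest is $70$, the order attained by
Howe's genus-$2$ Jacobian. The bound and the list of primes hold for every
abelian surface over $\QQ$ whose geometric endomorphism algebra is neither $\QQ$
nor a real quadratic field.
\end{abstract}

\maketitle

\section{Introduction}

An elliptic curve over $\QQ$ has at most $16$ rational torsion points, and only
the primes $2$, $3$, $5$, and $7$ can divide their number. For abelian surfaces,
in place of this theorem of Mazur~\cite{Mazur77}, we have a long list of
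examples, recently enlarged and catalogued by Balakrishnan, Najman, Shnidman,
and Sutherland~\cite{BNSS}. Many of the largest examples are Jacobians that are
\emph{split}, by which we mean isogenous over $\Qbar$ to a product of elliptic
curves. Howe, Lepr\'evost, and Poonen~\cite{HLP} obtained torsion subgroups of
order up to $128$ by gluing elliptic curves along their $2$-torsion, and
Howe~\cite{Howe} obtained a point of order $70$ by gluing along the $3$-torsion.

Explicit upper bounds are scarce. Clark and Xarles~\cite{CX} gave bounds for
surfaces with potentially good reduction, and Laga, Schembri, Shnidman, and
Voight~\cite{LSSV} gave much finer ones for surfaces whose geometric
endomorphism ring is a maximal quaternion order. Uniform boundedness is known in
every dimension over complex function fields~\cite{LY,GG}. Over number fields,
proofs of the conjectures of Vojta and Bombieri--Lang have lately been announced
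(see \cite[\S1.4]{Turcas}), but these conjectures do not say which orders occur,
and we make no use of them. A split surface acquires all its endomorphisms over
a field of degree at most $48$~\cite{FKRS},so Merel's theorem~\cite{Merel} bounds its torsion, but only by an enormous number.

In this paper we determine how far split surfaces can go.

\begin{theorem}\label{T:main}
Let $A$ be a split abelian surface over $\QQ$.
\begin{enumerate}
\item[(a)] The group $A(\QQ)_\tors$ has order at most $256$.
\item[(b)] Every prime dividing its order is one of $2$, $3$, $5$, $7$, $11$,
$13$, and $19$.
\item[(c)] If $A(\QQ)$ has a point of squarefree order $N$, then either $N$
divides $30$, $42$, or $70$, or $N$ is one of $11$, $13$, and $19$.
\item[(d)] If $A(\QQ)$ has a point of order $19$, then $A$ is isogenous over
$\QQ$ to $J_1(13)$, and $A(\QQ)_\tors\cong\ZZ/19\ZZ$.
\end{enumerate}
The bound in \textup{(a)} and every value in \textup{(b)} and \textup{(c)} are
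attained by principally polarized split surfaces.
\end{theorem}

In particular, no gluing construction, in any degree and over any field of
definition, can produce a genus-$2$ Jacobian over $\QQ$ with a point of
squarefree order greater than Howe's $70$.

\begin{corollary}\label{C:more}
Parts \textup{(a)} and \textup{(b)} of Theorem~\textup{\ref{T:main}} hold for
every abelian surface over $\QQ$ whose geometric endomorphism algebra is neither
$\QQ$ nor a real quadratic field. Part \textup{(b)} holds for every split
abelian threefold over $\QQ$.
\end{corollary}

We prove nothing about the two remaining classes of surfaces, and we do not
classify the orders that are not squarefree.

The main case is that of a surface that is geometrically isogenous to $E^2$, for
a curve $E$ without complex multiplication. Galois then acts on the
endomorphisms through a cyclic or dihedral group. In Section~\ref{S:squares} we
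show that the number of points fixed by a Galois element is the value of a binary
quadratic form that is often anisotropic at $2$ and $3$, and we dispose of the
dihedral case. In Section~\ref{S:cyclic} we turn the cyclic case into a question
about rational points on modular curves, which we answer by Mazur's method.
Section~\ref{S:quadratic} treats surfaces that split over a quadratic field,
where the evident bound is $24^2$ rather than $16^2$. We assemble the proofs in
Section~\ref{S:proofs}.

The description of the Tate module in Section~\ref{S:squares} goes back to
Ribet~\cite{Ribet}, and the Galois groups that arise there were classified
in~\cite{FKRS}. The use of trees in Section~\ref{S:cyclic} is due to
Elkies~\cite{Elkies}, and the formal immersion argument is an adaptation of
Mazur's~\cite{Mazur78} along the lines of Ellenberg~\cite{Ellenberg}.

\section{Counting fixed points}\label{S:prelim}

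Throughout, $G=\Gal(\Qbar/\QQ)$, the cyclotomic character is denoted by $\chi$,
and $t$ is the order of $A(\QQ)_\tors$. For $\sigma\in G$ we put
$P_\ell(\sigma)=\det(1-\sigma\mid V_\ell A)$, as in Katz~\cite{Katz}. If this is
nonzero, its $\ell$-part is the number of points of $A[\ell^\infty]$ fixed by
$\sigma$. Therefore
\begin{equation}\label{E:fixed}
v_\ell(t)\le v_\ell(P_\ell(\sigma))\qquad\text{for every }\sigma\in G.
\end{equation}
If a prime $p$ divides $t$, then by the Brauer--Nesbitt theorem the reduction of
every $G$-stable lattice in $V_pA$ has a trivial constituent. Recall also that a
representation in characteristic $p$ is semisimple if and only if its restriction
to a normal subgroup of index prime to $p$ is semisimple.

We use the following known results. Facts about particular elliptic curves and
newforms of small conductor are taken from~\cite{Cremona}.
\begin{enumerate}
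\item[(A)] The torsion subgroup of an elliptic curve over $\QQ$ is cyclic of
order $n\le 10$ or $12$, or is $\ZZ/2\times\ZZ/2n$ with $n\le4$. All of these
occur~\cite{Mazur77}.
\item[(B)] Over a quadratic field it is cyclic of order $n\le16$ or $18$, or is
$\ZZ/2\times\ZZ/2n$ with $n\le 6$, or $\ZZ/3\times\ZZ/3n$ with $n\le2$, or
$\ZZ/4\times\ZZ/4$. All of these occur~\cite{KM,Kamienny}.
\item[(C)] If an elliptic curve over $\QQ$ has a rational cyclic isogeny of
degree $N$, then $N\le19$ or $N\in\{21,25,27,37,43,67,163\}$. If
$N\in\{19,43,67,163\}$ the curve has complex multiplication, and if $N=37$ its
$j$-invariant is an integer~\cite{Mazur78,Kenku}.
\item[(D)] Let $\sigma$ be a \emph{Frobenius element} at a prime $q$, that is,
any lift of Frobenius to a decomposition group. For $\ell\ne q$, the
characteristic polynomial of $\sigma$ on $V_\ell A$ lies in $\ZZ[x]$ and does not
depend on $\ell$. Its roots have absolute value $1$, $\sqrt q$, or $q$, and they
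all have absolute value $\sqrt q$ if $A$ has potentially good reduction at $q$.
See \cite[Theorem~3]{ST} and \cite[Expos\'e~IX, \S4]{SGA7}.
\end{enumerate}
For $\sigma$ as in (D) we write $P(\sigma)$ for the integer $P_\ell(\sigma)$. By
\eqref{E:fixed}, the prime-to-$q$ part of $t$ divides $P(\sigma)$.

Our first lemma is a weak form of results in~\cite{CX}.

\begin{lemma}\label{L:good}
Let $A$ be an abelian surface over $\QQ$ with potentially good reduction
everywhere. Then $t\le120$, the odd part of $t$ is at most $33$, and every prime
factor of $t$ is at most $13$ or is equal to $19$.
\end{lemma}

\begin{proof}
The prime-to-$q$ part of $t$ is at most $(1+\sqrt q)^4$. For $q=2$, $3$, and $5$
this gives $33$, $55$, and $109$. If $15\nmid t$ then $t\le109$. Otherwise the
odd part of $t$ is $15$ and $t/3\le55$, so $t\le120$.

For a Frobenius element $\sigma$ at $2$ we have $P(\sigma)=c_1c_2$, where $c_1$
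and $c_2$ are the roots of a monic quadratic in $\ZZ[x]$ and
$|c_i-3|\le2\sqrt2$. Either the $c_i$ are integers between $1$ and $5$, or they
are $(s\pm\sqrt\Delta)/2$ with $\Delta\ge5$ and $s+\sqrt\Delta<11.7$. In the
second case either $s\le 8$ and $c_1c_2<16$, or $(s,\Delta)=(9,5)$ and
$c_1c_2=19$.
\end{proof}

\begin{lemma}\label{L:CM}
Suppose $A/\QQ$ is geometrically isogenous to $E^g$, where $g\le3$ and $E$ has
complex multiplication. Then every prime factor of $t$ is at most $7$.
\end{lemma}

\begin{proof}
Let $p$ be an odd prime factor of $t$. Choose a prime $q>400$ of good reduction
that is inert in the CM field and is a primitive root modulo $p$. These two
conditions are independent unless the CM field lies in $\QQ(\zeta_p)$, in which
case the second implies the first.

The reduction of $A$ at $q$ is supersingular, so its Frobenius eigenvalues are
$\sqrt q$ times roots of unity. For odd $k$, their $k$th elementary symmetric
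function is divisible by $q^{(k+1)/2}$ and has absolute value at most
$20q^{k/2}$, so it vanishes. The characteristic polynomial is therefore
$q^gH(x^2/q)$, where $H$ is a product of cyclotomic polynomials and has degree
$g$. Thus $\#A(\FF_q)$ is a product of factors of the form $q\pm1$, $q^2+1$, and
$q^2\pm q+1$. Since $p$ divides this number, the order of $q$ modulo $p$ is at
most $6$.
\end{proof}

\section{Twists of the square of an elliptic curve}\label{S:squares}

In this section and the next, $A$ is an abelian surface over $\QQ$ that is
geometrically isogenous to $E^2$, where $E/\Qbar$ has no complex multiplication.
Put
\[
W=\Hom(E,A_{\Qbar})\otimes\QQ\qquad\text{and}\qquad U_\ell=V_\ell E,
\]
so that $V_\ell A=U_\ell\otimes W$ and $\End(A_{\Qbar})\otimes\QQ=\End(W)$. Fix
a polarization of $A$ over $\QQ$. Taking the degree of its pullback to $E$ gives
a positive definite quadratic form on $W$.

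For each $\sigma\in G$ the curve $E^\sigma$ is isogenous to $E$. Choose
$\mu_\sigma\in\Hom(E,E^\sigma)\otimes\QQ$ whose degree $\delta_\sigma$ is a
squarefree positive integer; it is unique up to sign. Define
$g_\sigma\in\GL(W)$ and $h_\sigma\in\GL(U_\ell)$ by
\[
g_\sigma(\varphi)=\varphi^\sigma\circ\mu_\sigma
\qquad\text{and}\qquad
h_\sigma=\mu_\sigma^{-1}\circ\sigma .
\]
Then $\sigma$ acts on $V_\ell A$ as $h_\sigma\otimes g_\sigma$. We have
$\det h_\sigma=\chi(\sigma)/\delta_\sigma$, and $g_\sigma$ multiplies the
quadratic form by $\delta_\sigma$. The classes of $g_\sigma$ and $h_\sigma$
define continuous homomorphisms from $G$ to $\PGL(W)$ and $\PGL(U_\ell)$.

Let $\Gamma\subset\PGL(W)$ be the image of the first of these. Then
$\Gamma=\Gal(L/\QQ)$, where $L$ is the field of definition of the endomorphisms
of $A$. The elliptic curves in $A_{\Qbar}$ correspond to the lines in $W$,
compatibly with the action of $\Gamma$. We call an element of $\Gamma$ a
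\emph{rotation} or a \emph{reflection} according to the nature of the isometry
$g_\sigma/\sqrt{\delta_\sigma}$. An element of finite order in $\PGL_2(\QQ)$ has
order $1$, $2$, $3$, $4$, or $6$. So either $\Gamma$ has order at most $2$, or it
is a group of rotations of order $3$, $4$, or $6$, or it is dihedral of order
$4$, $6$, $8$, or $12$.

Fix $\sigma$, and write $a=\tr h_\sigma\in\QQ_\ell$, $\delta=\delta_\sigma$, and
$\chi=\chi(\sigma)$. The eigenvalues $\alpha,\beta$ of $\sqrt\delta\,h_\sigma$
satisfy
\begin{equation}\label{E:alpha}
\alpha+\beta=a\sqrt\delta\qquad\text{and}\qquad\alpha\beta=\chi,
\end{equation}
and the eigenvalues of $\sigma$ are their products with the eigenvalues of
$g_\sigma/\sqrt\delta$. For a reflection the latter are $\pm1$. For a rotation of
order $n>1$ we may choose the sign of $\mu_\sigma$ so that they are
$e^{\pm\pi i/n}$, and then
\[
P_\ell(\sigma)=\bigl((1+\chi)\cos(\pi/n)-a\sqrt\delta\bigr)^2
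               +(1-\chi)^2\sin^2(\pi/n).
\]
When $n\ne2$, the rationality of $\tr g_\sigma$ determines $\delta$. We obtain
Table~\ref{Tab}.

\begin{table}[ht]
\centering
\begin{tabular}{lcl}
\toprule
Image of $\sigma$ in $\Gamma$ & $\delta$ & $P_\ell(\sigma)$\\
\midrule
identity & $1$ & $(1+\chi-a)^2$\\
reflection & any & $(1+\chi)^2-\delta a^2$\\
rotation of order $2$ & any & $(1-\chi)^2+\delta a^2$\\
rotation of order $3$ & $1$ & $\bigl(3(1-\chi)^2+(1+\chi-2a)^2\bigr)/4$\\
rotation of order $4$ & $2$ & $\bigl((1-\chi)^2+(1+\chi-2a)^2\bigr)/2$\\
rotation of order $6$ & $3$ & $\bigl((1-\chi)^2+3(1+\chi-2a)^2\bigr)/4$\\
\bottomrule
\end{tabular}
\vskip1ex
\caption{The determinant of $1-\sigma$.}\label{Tab}
\end{table}

\subsection{Torsion at $2$ and $3$}
Let $2^r$ and $3^s$ be the numbers of roots of unity in $L$ of $2$-power and
$3$-power order.

\begin{lemma}\label{L:23}
\begin{enumerate}
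\item[(a)] If $\Gamma$ contains a rotation of order $4$ or $6$, then
$v_2(t)\le2r$ and $v_3(t)\le2s$.
\item[(b)] If $\Gamma$ contains a rotation of order $3$, then $v_2(t)\le2r$ and
$v_3(t)\le2s+1$.
\item[(c)] For an element of order $2$ in $\Gamma$, put $c=\delta$ if it is a
reflection and $c=-\delta$ if it is a rotation. If $\QQ_2(\sqrt c)/\QQ_2$ is
ramified then $v_2(t)\le2r+1$. If $c$ is not a square in $\QQ_3$ then
$v_3(t)\le2s$.
\end{enumerate}
\end{lemma}

\begin{proof}
Given an element of $\Gamma$ and a sign, the element has a lift $\sigma\in G$
with $v_2(1\pm\chi(\sigma))\le r$. Otherwise $\chi$ would be trivial modulo
$2^{r+1}$ on $\Gal(\Qbar/L)$. Likewise it has a lift with
$v_3(1\pm\chi(\sigma))\le s$.

If $c$ is a nonsquare in $\QQ_\ell$ and $y,z\in\QQ_\ell$ with $y\ne0$, then
\[
v_\ell(y^2-cz^2)\le2v_\ell(y)+e,
\]
where $e=0$ if $\ell$ is odd, $e=1$ if $\ell=2$ and $\QQ_2(\sqrt c)$ is ramified,
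and $e=2$ otherwise. Indeed, a unit congruent to $1$ modulo $\ell$ is a square
when $\ell$ is odd; and a $2$-adic unit congruent to $1$ modulo $4$ has an
unramified square root, which lies in $\QQ_2$ if the congruence holds modulo $8$.
Now apply \eqref{E:fixed} and Table~\ref{Tab}. For the last three rows we take
$c=-3$, $-1$, and $-3$, and these are nonsquares in both $\QQ_2$ and $\QQ_3$.
\end{proof}

\subsection{The dihedral case}

\begin{proposition}\label{P:dihedral}
Suppose that $\Gamma$ is not cyclic and that $A$ contains no elliptic curve
defined over a quadratic field. Then $t\le144$, and $t$ has no prime factor
greater than $3$.
\end{proposition}

\begin{proof}
The isometries $\pm g_\sigma/\sqrt{\delta_\sigma}$ form a nonabelian group
$\widetilde\Gamma$ of order $2\#\Gamma$. Let
$\widetilde G=G\times_\Gamma\widetilde\Gamma$, and let $p\ge5$ be prime. As a
representation of $\widetilde G$ we have
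$V_pA\otimes\Qbar_p=\rho\otimes\theta$, where $\theta$ is the given
representation of $\widetilde\Gamma$ and $\rho=\pm\sqrt{\delta_\sigma}\,h_\sigma$
has determinant $\chi$. Let $\bar\rho$ and $\bar\theta$ be the semisimplified
reductions. Since $p\nmid\#\widetilde\Gamma$, the representation $\bar\theta$ is
irreducible. The product $\bar\rho\otimes\bar\theta$ is semisimple, because its
restriction to $\ker\theta$ is. If $p$ divided $t$, then $\bar\rho$ would
therefore be dual to $\bar\theta$. But $\det\bar\theta$ has order $2$, while
$\det\bar\rho$ has order $p-1$. So $p\nmid t$.

Put $w=2^r3^s$. The largest abelian quotient of $\Gamma$ has order at most $4$,
so $w\le12$. If $\#\Gamma=6$ it has order $2$, and $w\le6$. Lemma~\ref{L:23} gives
$t\le w^2\le144$ when $\#\Gamma$ is $8$ or $12$, and $t\le3w^2\le108$ when
$\#\Gamma=6$.

Suppose $\#\Gamma=4$. Then $\Gamma$ contains two reflections and a rotation of
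order $2$, and the product of the three corresponding numbers $c$ is $-1$ times a
square. So one of them has a ramified square root over $\QQ_2$, and one of them is
a nonsquare in $\QQ_3$. Lemma~\ref{L:23} gives $t\le2w^2$, which is at most $128$
unless $L=\QQ(\zeta_{12})$.

In that last case, let $\sigma$ be a Frobenius element at $5$. Its image in
$\Gamma$ has order $2$, so $P(\sigma)=y^2-ca^2$ with $y=4$ or $y=6$. We have
$c\ne1$, since otherwise an eigenline of $g_\sigma$ would give an elliptic curve
in $A$ defined over a quadratic field. By computing at a prime $\ell\neq5$ where
$c$ is not a square, we see that $P(\sigma)\ne0$. By (D) and \eqref{E:alpha} we
have $|ca^2|=|\alpha+\beta|^2\le36$. Thus $t\le|P(\sigma)|\le72$.
\end{proof}

\section{Torsion points of order $13$, $17$, and $19$}\label{S:cyclic}

We keep the notation of Section~\ref{S:squares}, and now assume that $\Gamma$ is
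a group of rotations of order $n>1$. The $g_\sigma$ generate an imaginary
quadratic field $F\subset\End(W)$, which acts on $A$ up to isogeny over $\QQ$. If
$\sigma$ maps to a generator of $\Gamma$, then up to sign and conjugation
$g_\sigma$ is
\begin{equation}\label{E:g}
\sqrt{-\delta_\sigma},\qquad\zeta_6,\qquad1+i,\qquad\text{or}\qquad1+\zeta_6
\end{equation}
according as $n$ is $2$, $3$, $4$, or $6$. We may identify $V_\ell A$ with
$U_\ell\otimes F$, where $\sigma$ acts by $g_\sigma h_\sigma$. The $F$-linear
determinant of this action is $\eps\chi$, where
$\eps(\sigma)=g_\sigma/\overline{g_\sigma}$ is a faithful character of $\Gamma$.

The group $G$ acts through the $h_\sigma$ on the tree of homothety classes of
lattices in $U_\ell$. The orbits are finite, so $G$ fixes a vertex or stabilizes
an edge. An element $\sigma$ moves vertices by an odd distance exactly when
$\ell\mid\delta_\sigma$. So if $\ell$ divides no $\delta_\sigma$ there is a fixed
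vertex. Otherwise there is a stable edge, and it is reversed by exactly those
$\sigma$ with $\ell\mid\delta_\sigma$.

\begin{lemma}\label{L:split}
The field $L$ is real. Let $p$ be an odd prime that divides neither $n$ nor any
$\delta_\sigma$, and suppose $k=v_p(t)>0$. Then $p$ splits in $F$. Moreover,
there are lattices $\Lambda\subset\Lambda'$ in $U_p$, stable under every
$h_\sigma$, such that $\Lambda'/\Lambda$ is cyclic of order $p^k$ and, for one of
the embeddings $F\to\QQ_p$, every $g_\sigma h_\sigma$ acts trivially on
$\Lambda'/\Lambda$.
\end{lemma}

\begin{proof}
Complex conjugation $\kappa$ acts $F$-linearly on $H_1(A(\mathbb C),\QQ)$, with
eigenspaces of equal dimension. Its $F$-linear determinant is therefore $-1$, so
$\eps(\kappa)=1$ and $L$ is real. It follows that $g_\kappa=\pm1$ and that
$h_\kappa$ has eigenvalues $1$ and $-1$.

A fixed vertex at $p$ gives a lattice $\Lambda_0\subset U_p$ that is stable under
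every $h_\sigma$. The reduction of $\Lambda_0\otimes\mathcal O_F$ modulo some
prime $\pp$ over $p$ has a trivial constituent. So the $h_\sigma$ have a common
eigenline modulo $\pp$. This line is defined over $\FF_p$, because it is an
eigenline of $h_\kappa$. Thus the eigenvalues of each $h_\sigma$ modulo $\pp$ lie
in $\FF_p$, and one of them is $g_\sigma^{-1}$. By \eqref{E:g}, the prime $p$ is
unramified in $F$ and the $g_\sigma$ generate the residue field of $\pp$. Hence
$p$ splits.

Now $V_pA=V_\pp\oplus V_{\bar\pp}$, where $V_\pp$ is $U_p$ with the action
$g_\sigma h_\sigma$, and $V_{\bar\pp}=V_\pp\otimes\eps^{-1}$. The residual
constituents are $1$ and $\eps\chi$ for $V_\pp$, and $\eps^{-1}$ and $\chi$ for
$V_{\bar\pp}$. The last three of these are nontrivial, since $\chi$ and
$\eps\chi$ are odd and $p\nmid n$. Put $\Lambda=V_\pp\cap T_pA$. Then
$A(\QQ)[p^\infty]$ lies in $V_\pp/\Lambda$ and is cyclic. We take $\Lambda'$ to be
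its preimage in $V_\pp$.
\end{proof}

For the rest of this section we assume that $n$ is $3$, $4$, or $6$, and we put
$\delta=1$, $2$, or $3$ accordingly. Let $K=\QQ$ if $n=3$, and otherwise let $K$
be the quadratic subfield of $L$, which is real. Then $\delta_\sigma=1$ if
$\sigma$ fixes $K$, and $\delta_\sigma=\delta$ if it does not. Let $N$ be the
prime-to-$6$ part of $t$. Since $L$ is real, Lemma~\ref{L:23} shows that
\begin{equation}\label{E:tN}
t\mid12N\ \text{ if }n=3,\qquad\text{and}\qquad t\mid4N\ \text{ if }n=4\text{ or }6.
\end{equation}
By Lemma~\ref{L:split}, every prime factor of $N$ is congruent to $1$ modulo $n$.

\begin{lemma}\label{L:point}
There is a noncuspidal point $x\in X_0(\delta N)(K)$, whose underlying curve is
isogenous to $E$, such that $x^\sigma=w_\delta x$ whenever $\sigma$ acts
nontrivially on $K$.
\end{lemma}

\begin{proof}
Since $\End E=\ZZ$, an isomorphism class of curves isogenous to $E$ is the same
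thing as a choice of vertex in each tree, equal to the class of $T_\ell E$ for
almost all $\ell$. A cyclic isogeny of degree $M$ between such curves is a choice
of oriented path of length $v_\ell(M)$ in each tree. By the definition of
$h_\sigma$, Galois conjugation corresponds to our action on the trees.

At each $p\mid N$ we take the path from $\Lambda$ to $\Lambda'$ given by
Lemma~\ref{L:split}. At the prime $\delta$, if $\delta>1$, we take the stable
edge. At the other primes we take a fixed vertex, which can almost always be the
class of $T_\ell E$ because $E$ has finitely many conjugates. The involution
$w_\delta$ reverses the edge at $\delta$ and changes nothing else.
\end{proof}

\subsection{Rotations of order $3$}

\begin{proposition}\label{P:3}
If $n=3$, then either $t$ divides $84$ or $t=13$.
\end{proposition}

\begin{proof}
By Lemma~\ref{L:point} we may take $E$ to be a curve over $\QQ$ with a rational
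cyclic $N$-isogeny. By (C) we have $N\in\{1,7,13,37\}$. If $N=37$ then $j(E)$ is
integral, which contradicts Lemma~\ref{L:good}. In view of \eqref{E:tN}, it
remains to show that $t$ is prime to $6$ when $N=13$.

We may take every $\mu_\sigma$ to be the identity. Then $\psi(\sigma)=g_\sigma$
is a character of order $3$ or $6$, and $V_\ell A=V_\ell E\otimes F(\psi)$. If
$3\mid t$ then $E[3]$ is reducible, so $E$ has a rational $39$-isogeny, contrary
to (C).

If $2\mid t$ then $E[2]\otimes\FF_4$ has a character of order $3$ as a
constituent. So the image of $G$ in $\GL_2(\FF_2)$ has order $3$. The
discriminant of $E$ is then a square, and hence so is $j(E)-1728$, which is
nonzero. In the classical parametrization of $X_0(13)$ we have
\[
j-1728=\frac{(z^2+6z+13)(z^6+10z^5+46z^4+108z^3+122z^2+38z-1)^2}{z}.
\]
We get a rational point with $z\ne0$ on the curve $y^2=z(z^2+6z+13)$. But this is
the curve 52a1, whose only rational points are the identity and $(0,0)$.
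\end{proof}

\subsection{Rotations of order $4$ and $6$}

\begin{lemma}\label{L:immersion}
If $n$ is $4$ or $6$ and $N\notin\{1,5,7\}$, then $A$ has potentially good
reduction at $3$.
\end{lemma}

\begin{proof}
The integer $N$ has a divisor $M$ that is equal to $13$, to $25$ (if $\delta=2$),
to $49$ (if $\delta=3$), or to a prime at least $17$. Let $x$ be the image on
$X=X_0(\delta M)$ of the point of Lemma~\ref{L:point}. We first construct a
morphism $u\colon X\to B$ over $\QQ$, to an abelian variety with $B(\QQ)$ finite,
such that $u(\infty)=0$, such that $u\circ w_\delta=u$, and such that $u$ is a
formal immersion at $\infty$ in characteristic $3$. We use Mazur's
result~\cite[Proposition~3.1]{Mazur78} that if $9\nmid m$, the map from $X_0(m)$
to a nonzero new optimal quotient of $J_0(m)$ that sends $\infty$ to $0$ is such
a formal immersion.

Suppose $M$ is $49$ or a prime at least $17$. Let $u_0\colon X_0(M)\to B$ be the
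map to $J_0(49)$ or to the Eisenstein quotient of $J_0(M)$, respectively; the
latter has rank $0$ by~\cite{Mazur77}. Let $\pi\colon X\to X_0(M)$ be the
forgetful map, and put $u=u_0\pi+u_0\pi w_\delta$. In the Tate parameters at
$\infty$, the maps $\pi$ and $\pi w_\delta$ are $q\mapsto q$ and
$q\mapsto q^\delta$. So $u$ and $u_0$ induce the same map on cotangent spaces.

Otherwise $\delta M$ is $26$, $39$, or $50$. At each of these levels there is an
optimal elliptic curve $B$ of rank $0$ on which $w_\delta$ acts as $+1$. If
$u_0\colon X\to B$ is its modular parametrization, then $u_0w_\delta-u_0$ is a
constant of order at most $2$, and we take $u=2u_0$.

Now suppose the curve underlying $x$ has potentially multiplicative reduction at
a place $v$ of $K$ over $3$. Then $x$ specializes to a cusp at $v$. If $M$ is
prime, the Atkin--Lehner group is transitive on the cusps. If $M$ is $25$ or $49$,
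the cusps outside the orbit of $\infty$ lie over cusps of $X_0(M)$ with residue
field $\QQ(\zeta_5)$ or $\QQ(\zeta_7)$. These reduce to points of degree $4$ or
$6$ over $\FF_3$, whereas $v$ has degree at most $2$. So after applying an
Atkin--Lehner involution we may assume that $x$ specializes to $\infty$.

The point $u(x)$ is rational, because $u\circ w_\delta=u$. It is therefore
torsion. It specializes to $0$ at the odd prime $3$, so it is $0$
(see \cite[\S1]{Mazur78}). Since $u$ is a formal immersion we find that
$x=\infty$, a contradiction.
\end{proof}

\begin{proposition}\label{P:46}
If $n$ is $4$ or $6$, then $t\le49$. Either all the prime factors of $t$ divide
$70$, or $t=13$, or $t=19$ and $n=6$.
\end{proposition}

\begin{proof}
If $N\in\{1,5,7\}$ this follows from \eqref{E:tN}. Otherwise let $\sigma$ be a
Frobenius element at $3$, so that $\chi=3$. Since $3\nmid t$, we know that $t$
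divides $P(\sigma)$. By Lemma~\ref{L:immersion}, (D), and \eqref{E:alpha}, the
number $a\sqrt{\delta_\sigma}$ is a real algebraic integer whose square is at
most $12$.

If the image of $\sigma$ in $\Gamma$ has order $2$, then $4\le P(\sigma)\le16$.
In the other cases $\tr g_\sigma$ is a nonzero rational number, and
$a\tr g_\sigma$ is an integer. So $a$ is rational, and hence $a\in\ZZ$.
Table~\ref{Tab} then leaves the following values of $P(\sigma)$:
\[
\begin{array}{lll}
\text{order }1\colon & (4-a)^2 & \in\{1,4,9,16,25,36,49\},\\
\text{order }3\colon & (2-a)^2+3 & \in\{3,4,7,12,19,28\},\\
\text{order }4\colon & 2(2-a)^2+2 & \in\{2,4,10,20,34\},\\
\text{order }6\colon & 3(2-a)^2+1 & \in\{1,4,13,28,49\}.
\end{array}
\]
Every odd prime factor of $t$ is $1$ modulo $n$, so it remains only to exclude
$17$. If $17\mid t$ then $n=4$, and Lemma~\ref{L:point} gives a noncuspidal point
of $X_0(34)$ over a real quadratic field. There are no such rational points, by
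(C), and Ozman and Siksek~\cite{OS} show that every quadratic point of $X_0(34)$
is defined over $\QQ(\sqrt{-1})$, $\QQ(\sqrt{-2})$, or $\QQ(\sqrt{-15})$.
\end{proof}

\subsection{Torsion points of order $19$}

\begin{proposition}\label{P:19}
The surfaces with $n=6$ and $t=19$ lie in a single isogeny class over $\QQ$.
\end{proposition}

\begin{proof}
By Lemma~\ref{L:point}, such a surface gives a rational point on
$Y=X_0(57)/w_3$ that is neither a cusp nor a CM point. The curve $Y$ has genus
$2$. A basis for its regular differentials is given by
\[
f_1=f(\tau)+3f(3\tau)=q+q^3+\cdots
\qquad\text{and}\qquad
f_2=q-2q^2-q^3+\cdots,
\]
where $f$ is the newform of level $19$ and $f_2$ is the newform 57a. The
involution $w=w_{19}$ acts by $-1$ on $f_1$ and by $+1$ on $f_2$. Let $\iota$ be
the hyperelliptic involution. Then $Y'=Y/\langle w\iota\rangle$ is an elliptic
curve of conductor $19$, so it has at most three rational points.

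We can name three. The two cusps of $Y$ are $\infty$ and $w\infty$. Since
$f_2/f_1=1-2q+\cdots$, the point $\infty$ is not fixed by $\iota$, so the cusps
have distinct images in $Y'$. The involution $w$ has exactly two fixed points on
$Y$, and they are CM points. They are exchanged by $w\iota$, because the
stabilizer of a point is cyclic. So they form a fiber of $Y\to Y'$, lying over a
third rational point. It follows that the only rational points of $Y$ that can be
neither cusps nor CM points are $\iota\infty$ and $w\iota\infty$. These are
exchanged by $w$, so they determine a single geometric isogeny class of elliptic
curves.

Now let $A$ and $A'$ be two surfaces as in the statement. We may use the same $E$
and the same $\mu_\sigma$ for both, and so the same $h_\sigma$. Identify their
fields $F$ in such a way that the trivial constituent modulo $19$ occurs at the
same prime $\pp$. The ratio $\psi(\sigma)=g'_\sigma/g_\sigma$ is a homomorphism
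$G\to F^*$ with open kernel, so its values are sixth roots of unity. The
constituents of $A'$ modulo $\pp$ are $\psi$ and $\psi\eps\chi$. The second is
nontrivial, because $\chi$ has order $18$ modulo $19$. So $\psi$ is trivial modulo
$\pp$, and hence is trivial. The Tate modules of $A$ and $A'$ are thus isomorphic
after tensoring with $\QQ$, and the surfaces are isogenous by Faltings'
theorem~\cite{Faltings}.
\end{proof}

\section{Surfaces that split over a quadratic field}\label{S:quadratic}

\begin{lemma}\label{L:big}
Let $E$ be an elliptic curve over a quadratic field $K$, with torsion subgroup
$\ZZ/2\times\ZZ/10$ or $\ZZ/2\times\ZZ/12$. Then $E$ is isomorphic over $K$ to its
Galois conjugate.
\end{lemma}

\begin{proof}
Let $H$ be the group in question, and let $X/\QQ$ be the compactified fine moduli
space of elliptic curves with an embedding of $H$. In the two cases $X$ is the
elliptic curve $y^2=x^3+x^2-x$, with $6$ rational points, and the elliptic curve
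$y^2=x^3-x^2+x$, with $4$ rational points (see~\cite{KN}). As a curve over $\QQ$,
it therefore has $12$ or $8$ automorphisms. The group $\Aut(H)/\{\pm1\}$ acts
faithfully on $X$, and it too has order $12$ or $8$. So every rational
automorphism of $X$ changes the embedding of $H$ and leaves the elliptic curve
alone. Finally, if $x\in X(K)$ has conjugate $x'$, then $z\mapsto(x+x')-z$ is a
rational automorphism that takes $x$ to $x'$.
\end{proof}

\begin{proposition}\label{P:quad}
Let $A/\QQ$ be an abelian surface that contains an elliptic curve defined over a
field $K$ of degree at most $2$. Then $t\le256$, and the product of the primes
dividing $t$ either divides $30$, $42$, or $70$, or is equal to $11$ or $13$.
\end{proposition}

\begin{proof}
Let $E_1\subset A_K$ be the elliptic curve and let $E_2=A_K/E_1$. Then
\begin{equation}\label{E:product}
t\ \text{ divides }\ \#E_1(K)_\tors\cdot\#E_2(K)_\tors .
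\end{equation}
If we can take $K=\QQ$, the proposition follows from (A). So assume that $A$ is
simple over $\QQ$. Then $E_2$ is $K$-isogenous to the conjugate of $E_1$, and $A$
is isogenous to both $\Res_{K/\QQ}E_1$ and $\Res_{K/\QQ}E_2$.

Let $R$ be the product of the primes dividing the right-hand side of
\eqref{E:product}. For each $p\mid R$, the module $E_1[p]$ has a trivial
constituent. If that constituent is not a submodule, a $p$-isogeny turns it into
one without affecting the torsion at other primes. So some curve over $K$ has a
point of order $R$. By (B), we have $R\le15$. This proves the second assertion.

Suppose $t>256$. By \eqref{E:product}, one of the two curves, say $E$, has more
than $16$ torsion points over $K$. Its torsion subgroup is $\ZZ/18$,
$\ZZ/2\times\ZZ/10$, or $\ZZ/2\times\ZZ/12$, and so $R$ is $6$ or $10$. By
Lemma~\ref{L:good}, the curve $E$ has no complex multiplication. In the first
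case, Bosman, Bruin, Dujella, and Najman~\cite{BBDN} show that the endomorphism
algebra of $\Res_{K/\QQ}E$ over $\QQ$ contains $F=\QQ(\sqrt{-2})$. In the other two
cases, the isomorphism of Lemma~\ref{L:big} gives a nonscalar endomorphism of
$\Res_{K/\QQ}E$ whose square is $\pm1$. The sign is negative because $A$ is
simple, so the algebra contains $F=\QQ(\sqrt{-1})$.

In all three cases it follows that $A_K$ is isogenous to $E^2$ over $K$. We are
in the situation of Section~\ref{S:cyclic}, with $L=K$ and $n=2$, and with
$\delta_\sigma\in\{1,2\}$. The field $K$ is real by Lemma~\ref{L:split}, so
Lemma~\ref{L:23}(c) gives $v_2(t)\le3$. In the second and third cases,
\eqref{E:product} and (B) show that the odd part of $t$ is at most $5\cdot5$ and
$3\cdot9$, respectively. In the first case we apply Lemma~\ref{L:split} with
$p=3$. For $\sigma$ fixing $K$ we may take $g_\sigma=1$, so the lattice $\Lambda$
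belongs to a curve over $K$ with a point of order $3^{v_3(t)}$. By (B) we have
$v_3(t)\le2$. In every case $t\le8\cdot27<256$, a contradiction.
\end{proof}

\section{Proofs of the main results}\label{S:proofs}

\begin{proof}[Proof of Theorem~\textup{\ref{T:main}}]
If the two geometric factors of $A$ are not isogenous, then $A_{\Qbar}$ contains
exactly two elliptic curves, and Proposition~\ref{P:quad} applies. So assume that
$A$ is geometrically isogenous to $E^2$.

Suppose $E$ has complex multiplication. By Lemmas~\ref{L:good} and~\ref{L:CM} we
have $t\le120$, the prime factors of $t$ are at most $7$, and $105\nmid t$. So
every squarefree divisor of $t$ divides $30$, $42$, or $70$.

Suppose $E$ has no complex multiplication. By Proposition~\ref{P:quad} we may
assume that $A$ contains no elliptic curve over a quadratic field, so that
$\#\Gamma>2$. Parts (a), (b), and (c) now follow from
Propositions~\ref{P:dihedral}, \ref{P:3}, and~\ref{P:46}.

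These arguments also show that $19$ divides $t$ only in the situation of
Proposition~\ref{P:19}. The genus-$2$ Jacobian $J_1(13)$ has a rational point of
order $19$. It is split, because $X_1(13)$ has a dihedral group of $12$ geometric
automorphisms, and hence has a nonhyperelliptic involution (see~\cite{MT}). This
proves (d).

The square of an elliptic curve with torsion subgroup $\ZZ/2\times\ZZ/8$ has
$256$ torsion points. Products of elliptic curves give the orders $30=5\cdot6$,
$42=6\cdot7$, and $70=7\cdot10$. By (B), Weil restrictions give the orders $11$
and $13$. All of these surfaces, like $J_1(13)$, are principally polarized.
\end{proof}

\begin{proof}[Proof of Corollary~\textup{\ref{C:more}}]
Let $A$ be a surface as in the first statement. If $A$ is not split, its
geometric endomorphism algebra is a quaternion division algebra or a quartic CM
field. Neither can act on the rational character group of a torus of dimension
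$1$ or $2$. So $A$ has potentially good reduction everywhere, and
Lemma~\ref{L:good} applies.

Now let $A$ be a split threefold, and let $p\ge5$ be a prime factor of $t$. If
$A$ is not simple over $\QQ$, we apply (A) and Theorem~\ref{T:main} to a
subvariety and the corresponding quotient. If $A$ is simple, then $G$ permutes
its geometric isotypic components transitively, so there are three of them or one.

If there are three, then $A$ is isogenous to $\Res_{K/\QQ}E$ for a cubic field
$K$. The Galois closure of $K$ has degree prime to $p$, so induction from $K$
preserves semisimplicity modulo $p$. By Frobenius reciprocity $E[p]$ has a trivial
constituent, so some curve over $K$ has a point of order $p$.
Parent~\cite{Parent00,Parent03} shows that this forces $p\le13$.

If there is one, then $A$ is geometrically isogenous to $E^3$, and by
Lemma~\ref{L:CM} we may assume that $E$ has no complex multiplication. Define $W$,
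$g_\sigma$, and $h_\sigma$ as in Section~\ref{S:squares}. Since
$(\det g_\sigma)^2=\delta_\sigma^3$ we have $\delta_\sigma=1$, and we choose the
sign of $\mu_\sigma$ so that $\det g_\sigma=1$. Then $g$ and $h$ are linear
representations of $G$. Because $A$ is simple, $g$ is irreducible over $\QQ$. Its
image, a finite subgroup of $\operatorname{SO}(W)$, is therefore isomorphic to
$A_4$ or $S_4$, and $g$ is absolutely irreducible modulo $p$. As in the proof of
Proposition~\ref{P:dihedral}, the dual of $\bar g$ must be a constituent of
$\bar h$. This is impossible, since $\bar h$ has dimension $2$.
\end{proof}

\begin{remark}
Split Jacobians of smooth genus-$2$ curves are known with points of order $21$
and $30$~\cite{HLP}, of order $70$~\cite{Howe}, and of order $19$. So
Theorem~\ref{T:main}(c) settles the squarefree orders for such Jacobians as well,
apart from $11$, $13$, and $42$, which we leave open.
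\end{remark}

\begin{remark}
The theorem can also be read as a criterion for geometric simplicity. For
instance, the Jacobians with points of order $29$, $33$, $34$, and $39$ listed
in~\cite{Howe} are geometrically simple because of those orders alone.
\end{remark}

\end{document}
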